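\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rf}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\JS}{\langle\nabla\rangle^{S}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[A convergent expansion for the cubic NLS]{A convergent expansion for the
probabilistic local well-posedness of the cubic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

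\begin{abstract}
We consider the cubic Schr\"odinger equation
\[
(i\partial_t+\Delta)u=\pm|u|^2u \quad\text{on } [0,T)\times\R^d,\qquad d\ge3,
\]
started from the unit-scale Wiener randomization of a function $f\in H^S(\R^d)$.
Casteras, F\"oldes, and Uraltsev constructed local solutions almost surely for
$S>\max\big(\frac{d-3}{4},\frac{d-4}{2}\big)$. We give a short proof of their
theorem that works for every $S>0$ in every dimension $d\geq 3$. It also gives
uniqueness, and global existence and scattering for small data.

We sum the whole multilinear expansion of the flow. There is no remainder term,
so no gain of derivatives is needed. The proof quotes only the classical
Strichartz estimate and the fractional Leibniz rule.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{eq:NLS}
\begin{cases}
(i\partial_t+\Delta)u=\pm|u|^2u & \text{on } [0,T)\times\R^d,\\
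u(0)=\phi\in H^S(\R^d),
\end{cases}
\end{equation}
in dimension $d\ge3$. Scaling singles out the exponent
$\mathfrak{s}_c=\frac{d-2}{2}$: the problem is locally well-posed for
$S\ge\mathfrak{s}_c$ and ill-posed below it \cite{Caz03,CCT03}. Casteras,
F\"oldes, and Uraltsev \cite[Theorem 1.1]{CFU24} showed that, for randomized data,
solutions still exist almost surely when
\[
S>S_{\min}\coloneqq\max\Big(\frac{d-3}{4},\frac{d-4}{2}\Big).
\]
Their proof develops a theory of directional space-time norms to show that $u$
is, up to finitely many explicit terms, smoother than $H^{\mathfrak{s}_c}$. We
give a different and much shorter proof, which needs only $S>0$.

Solutions are understood in the mild sense, $u=e^{it\Delta}\phi+\cN(u,u,u)$, where
\[
\cN(u_1,u_2,u_3)(t)\coloneqq\mp i\int_0^te^{i(t-s)\Delta}
\big(u_1\overline{u_2}u_3\big)(s)\dd s .
\]
Throughout, $\rf$ is the unit-scale Wiener randomization of $f\neq0$, described
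in Section~\ref{sec:randomization}.

\begin{theorem}[Local well-posedness]\label{thm:local}
Let $d\ge3$, $S>0$, and $f\in H^S(\R^d)$. There is a random time $T$, almost
surely positive, such that \eqref{eq:NLS} with $\phi=\rf$ has a solution
\[
u\in C^0\big([0,T);H^S(\R^d)\big)\cap L^{d+2}\big([0,T)\times\R^d\big).
\]
It is the only solution in $C^0([0,T);L^2)\cap L^{d+2}([0,T)\times\R^d)$.
Moreover, with $C$ independent of $f$,
\begin{equation}\label{eq:tail}
\PP(T>t)\ge1-C\exp\Big(-\frac{t^{-1/d}}{C\|f\|_{H^S}^2}\Big)
\qquad\text{for all } t\in(0,1).
\end{equation}
\end{theorem}

This contains \cite[Theorem 1.1]{CFU24} and extends its range for all $d\ge4$.
The same argument covers small data for all times.

\begin{theorem}[Global well-posedness and scattering for small data]
\label{thm:global}
The time $T$ of Theorem~\ref{thm:local} satisfies
\[
\PP(T=\infty)\ge1-C\exp\Big(-\frac{1}{C\|f\|_{H^S}^2}\Big).
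\]
Almost surely on $\{T=\infty\}$, the solution scatters: $e^{-it\Delta}u(t)$
converges in $H^S$ as $t\to\infty$.
\end{theorem}

The paper \cite{CFU24} also shows that the higher terms of the expansion, and
its remainder, are smoother than the datum and scatter in stronger norms. Its
existence proof depends on those smoothing estimates. Ours avoids them, and we
do not reprove them.

We construct the solution as $u=\sum_{n\ge1}z_n$, where
\begin{equation}\label{eq:zn}
z_1\coloneqq e^{it\Delta}\phi,\qquad
z_n\coloneqq\sum_{\substack{n_1+n_2+n_3=n\\ n_j\ge1}}
\cN(z_{n_1},z_{n_2},z_{n_3})\quad(n\ge2).
\end{equation}
By Lemma~\ref{lem:multilinear} below, $z_n$ is well defined once
$z_1,\dots,z_{n-1}$ lie in $L^{d+2}_{t,x}$. The two theorems above follow from a
deterministic statement and a probabilistic one. In both, $I=[0,T_0)$ with
$0<T_0\le\infty$, and
\[
\kappa=\kappa(T_0)\coloneqq\min\big(1,T_0^{1/(2d)}\big).
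\]

\begin{theorem}[Deterministic summation of the expansion]\label{thm:det}
For each $S>0$ there is $\delta=\delta(d,S)\in(0,1]$ with the following property.
If $\phi\in H^S$ and
\begin{equation}\label{eq:small}
\sum_{n\ge1}\|z_n\|_{L^{d+2}(I\times\R^d)}\le\delta,
\end{equation}
then $u=\sum_nz_n$ belongs to $C^0(I;H^S)\cap L^{d+2}(I\times\R^d)$ and solves
\eqref{eq:NLS}. It is the only solution in $C^0(I;L^2)\cap L^{d+2}(I\times\R^d)$.
If $T_0=\infty$, it scatters in $H^S$.
\end{theorem}

\begin{theorem}[Probabilistic estimates on the expansion]\label{thm:prob}
Let $S>0$, $f\in H^S$, and $\phi=\rf$. There is $C_1$, independent of $f$, such
that for every $T_0$ and every $\lambda\ge1$, with probability at least
$1-4e^{-\lambda^2}$,
\[
\|z_n\|_{L^{d+2}(I\times\R^d)}\le\big(C_1\kappa\lambda\|f\|_{H^S}\big)^n
\qquad\text{for all } n\ge1 .
\]
\end{theorem}

\subsection{The unit-scale Wiener randomization}\label{sec:randomization}

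Let $\psi\ge0$ be smooth and supported in $[-1,1]^d$, with
$\sum_{k\in\Z^d}\psi(\cdot-k)=1$. Put
$\widehat{Q_kf}=\psi(\cdot-k)\widehat f$ and
\[
\rf\coloneqq\sum_{k\in\Z^d}g_kQ_kf .
\]
Here the $g_k$ are independent, centered, uniformly sub-Gaussian complex random
variables, for instance standard Gaussians. After moving a constant factor from
the $g_k$ to $f$, we may assume that
\begin{equation}\label{eq:g}
\E g_k=0,\qquad \E e^{|g_k|^2}\le2 .
\end{equation}

In \cite{CFU24} the $g_k$ are only stated to have finite moments, but the proof
there uses both the zero mean and sub-Gaussian growth of the moments. The latter
is needed for a bound like \eqref{eq:tail}. Indeed, in the focusing case with
$\widehat f\in C_c^\infty$, the datum $\rf$ lies in a finite-dimensional space of
Schwartz functions, whose large elements all blow up before time $1/2$ by the
virial argument \cite{Gla77}. Then \eqref{eq:tail}, applied to multiples of $f$,
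forces $\|\rf\|_{L^2}$ to be sub-Gaussian. The almost-sure conclusions do hold for
centered variables with finite moments; see Proposition~\ref{prop:heavy}.

\subsection{Motivation and history}

\subsubsection*{NLS on the torus}
Random data entered the subject through Bourgain's work on Gibbs measures
\cite{Bou94,Bou96}. Burq and Tzvetkov \cite{BT08} then randomized arbitrary
supercritical data for the wave equation. For the renormalized NLS on
$\mathbb{T}^d$, Deng, Nahmod, and Yue reached all regularities above the
probabilistic scaling with their theory of random tensors \cite{DNY22}.
Non-algebraic powers were recently treated by Luo \cite{Luo26}.

\subsubsection*{NLS on Euclidean space}
B\'enyi, Oh, and Pocovnicu \cite{BOP15} solved \eqref{eq:NLS} with
Wiener-randomized data for $S>\frac{d-1}{d+1}\mathfrak{s}_c$. The range was
widened in \cite{DLM19,BOP19,SSW21,CFU22}, and then to $S>S_{\min}$ in
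\cite{CFU24}. The sequel \cite{CFOU24} carries the method of \cite{CFU24} over to
general dispersion relations, with the same threshold for the Laplacian. We know
of no lower threshold for solutions in $C^0([0,T);H^S)$ with this randomization.
All these works need a remainder of at least critical regularity, which is why
their thresholds grow with $d$. Pocovnicu and Wang \cite{PW18} use the dispersive
estimate instead, and obtain solutions in $L^p$-based spaces with $p>2$.

Several of our ingredients have precedents. Power series indexed by ternary
trees were used by Christ \cite{Chr07} and Oh \cite{Oh17}. Finitely many trees,
with chaos estimates and Bernstein's inequality on unit cubes, are used in
\cite{CFU24}. Exploiting the independence of high and low frequencies is central
to \cite{Bri21,DNY22}. Inductions in which random leaves are replaced by
deterministic functions occur in the spectral gap approach to parabolic equations
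\cite{LOTT24,CM26}. The principle that polynomial losses along a tree need not
destroy exponential bounds goes back to Siegel \cite{Sie42}. Our contribution is
to combine these so that trees of all sizes are controlled at once.

\subsection{Outline of the paper}

We use a Strichartz norm $X$, at the level of $L^2$, and a stronger Lebesgue norm
$Y$. The Duhamel term is bounded in $X$ by one factor in $X$ and two in $Y$. To
iterate we must return from $X$ to $Y$. Bernstein's inequality does so, at the
price of a power of the diameter of the Fourier support.

We expand $z_n$ in trees whose leaves are dyadic blocks of $\rf$, and give each
tree a weight $h$ that is additive over its leaves. Two observations then finish
the proof.
\begin{itemize}
\item With high probability, a random leaf whose frequency exceeds a fixed power
of $h$ can be replaced by a deterministic leaf supported in one unit-scale cube.
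After this, Bernstein's inequality costs only a power of $h$.
\item This cost is compatible with a bound $e^h$, provided that at each vertex the
heaviest subtree is the one measured in $X$.
\end{itemize}

\subsubsection*{Organization of the paper}
Section~\ref{sec:multilinear} collects the deterministic estimates, and
Section~\ref{sec:det} proves Theorem~\ref{thm:det}. Both are standard. The main
argument, the proof of Theorem~\ref{thm:prob}, is in Section~\ref{sec:prob}.
Section~\ref{sec:conclusion} deduces Theorems~\ref{thm:local}
and~\ref{thm:global}. Appendix~\ref{sec:chaos} proves the moment bound that we use.

\subsection{Notation}

\begin{itemize}
\item $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\dd x$. Cubes have sides
parallel to the axes.
\item $\|u\|_r$ is the norm in $L^r(I\times\R^d)$, and $r'$ is the dual exponent.
\item $N$ ranges over $\{1,2,4,\dots\}$. For $k\in\Z^d$, $N_k$ is the least such
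$N$ with $|k|_\infty\le N$.
\item Implicit constants depend only on $d$ and $S$, and in
Proposition~\ref{prop:heavy} on the moments of the $g_k$.
\end{itemize}

\section{The linear and multilinear estimates}\label{sec:multilinear}

Let $q=\frac{2(d+2)}{d}$, so that $2<q\le4\le d+2\le2d$. We set
\[
\|u\|_X\coloneqq\sup_{t\in I}\|u(t)\|_{L^2}+\|u\|_q,\qquad
\|u\|_{X^S}\coloneqq\|\JS u\|_X,
\]
\[
\|u\|_Y\coloneqq\max\big(\|u\|_4,\|u\|_{2d}\big)\ge\|u\|_{d+2}.
\]
Elements of $X$ are required to be continuous from $I$ to $L^2$. The exponents in
$Y$ are even integers, which makes moments easy to compute.

We quote two results. The first is the Strichartz estimate
\cite[Theorem 2.3.3]{Caz03}: uniformly in $I$,
\begin{equation}\label{eq:strichartz}
\Big\|e^{it\Delta}\phi+\int_0^te^{i(t-s)\Delta}F(s)\dd s\Big\|_X
\lesssim\|\phi\|_{L^2}+\|F\|_{q'} .
\end{equation}
The second is the fractional Leibniz rule \cite[Theorem 1]{GO14}: for $S>0$ and
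exponents in $(1,\infty)$ with
$\frac1r=\frac1{p_1}+\frac1{r_1}=\frac1{p_2}+\frac1{r_2}$,
\begin{equation}\label{eq:leibniz}
\|\JS(vw)\|_{L^r}\lesssim\|\JS v\|_{L^{p_1}}\|w\|_{L^{r_1}}
+\|v\|_{L^{p_2}}\|\JS w\|_{L^{r_2}} .
\end{equation}

\begin{lemma}\label{lem:multilinear}
For each $i\in\{1,2,3\}$,
\begin{equation}\label{eq:tri}
\|\cN(u_1,u_2,u_3)\|_X\lesssim\|u_i\|_X\prod_{j\ne i}\|u_j\|_{d+2}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:triS}
\|\cN(u_1,u_2,u_3)\|_{X^S}\lesssim\|\JS(u_1\overline{u_2}u_3)\|_{q'}
\lesssim\sum_{i=1}^3\|u_i\|_{X^S}\prod_{j\ne i}\|u_j\|_{d+2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\frac1{q'}=\frac1q+\frac2{d+2}$. So \eqref{eq:tri} follows from
\eqref{eq:strichartz} and H\"older's inequality. For \eqref{eq:triS}, use
\eqref{eq:strichartz}, then \eqref{eq:leibniz} twice in $x$, and H\"older's
inequality in $t$.
\end{proof}

\begin{lemma}[Bernstein's inequality]\label{lem:bernstein}
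If $\widehat u(t)$ is supported in a fixed cube of side $\rho\ge1$ for all
$t\in I$, then $\|u\|_Y\le\kappa\rho^{d/2}\|u\|_X$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz on the Fourier side, $\|u\|_\infty\le\rho^{d/2}\|u\|_X$. Let
$r\in\{4,2d\}$. Interpolating with $\|u\|_q\le\|u\|_X$ gives
$\|u\|_r\le\rho^{d/2}\|u\|_X$. If $T_0\le1$, interpolating with
$\|u\|_2\le T_0^{1/2}\|u\|_X$ instead gains the factor $T_0^{1/r}\le\kappa$.
\end{proof}

\section{The deterministic series}\label{sec:det}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
\textbf{Existence.} By \eqref{eq:triS} and induction, every $z_n$ lies in $X^S$.
By \eqref{eq:strichartz}, \eqref{eq:triS}, and \eqref{eq:small}, the partial sums
$s_M=\sum_{n\le M}\|z_n\|_{X^S}$ satisfy
\[
s_M\le C\|\phi\|_{H^S}+C\delta^2s_M .
\]
Choose $\delta$ with $C\delta^2\le\frac12$. Then $u=\sum_nz_n$ converges
absolutely in $X^S\cap L^{d+2}$. By \eqref{eq:triS} we may expand $\cN(u,u,u)$
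term by term, and \eqref{eq:zn} gives $\cN(u,u,u)=u-z_1$.

\textbf{Uniqueness.} Let $u,v\in C^0(I;L^2)\cap L^{d+2}$ be solutions with
$u(t_0)=v(t_0)$, and let $J=[t_0,t_0+\eta]\subset I$. Since $2<q<d+2$, both belong
to $X$ on $J$. With all norms taken over $J$, \eqref{eq:tri} gives
\[
\|u-v\|_X\lesssim\big(\|u\|_{d+2}+\|v\|_{d+2}\big)^2\|u-v\|_X .
\]
So $u=v$ on $J$ for small $\eta$. By continuity, solutions with the same datum
agree on $I$.

\textbf{Scattering.} Let $T_0=\infty$. By \eqref{eq:triS},
$F=\JS(|u|^2u)\in L^{q'}$. By \eqref{eq:strichartz},
\[
\|e^{-it_2\Delta}u(t_2)-e^{-it_1\Delta}u(t_1)\|_{H^S}
\lesssim\|F\|_{L^{q'}([t_1,t_2]\times\R^d)},
\]
which tends to $0$ as $t_1,t_2\to\infty$.
\end{proof}

\section{Probabilistic estimates}\label{sec:prob}

Fix $I$ and $\lambda\ge1$, and set
\[
\eps\coloneqq S/4,\qquad D\coloneqq d(1+1/\eps).
\]
Let $B$ be a large constant, depending only on $d$ and $S$; each of the finitely
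many lower bounds on it is stated where it is used.

Write $Q_kf=AN_k^{-S}a_kv_k$, where
\[
A^2\coloneqq\sum_kN_k^{2S}\|Q_kf\|_{L^2}^2\lesssim\|f\|_{H^S}^2,\qquad
a_k\coloneqq\frac{N_k^S\|Q_kf\|_{L^2}}{A},\qquad
v_k\coloneqq\frac{Q_kf}{\|Q_kf\|_{L^2}},
\]
and $v_k=0$ if $Q_kf=0$. Thus $\sum_ka_k^2=1$, $\|v_k\|_{L^2}\le1$, and
$\widehat{v_k}$ is supported in $k+[-1,1]^d$. These cubes have bounded overlap, so
$\|\rf\|_{H^S}^2\lesssim A^2\sum_ka_k^2|g_k|^2<\infty$ almost surely. We group the
terms of $\rf$ into dyadic blocks:
\begin{equation}\label{eq:blocks}
w_N\coloneqq\frac{1}{\lambda N^{\eps}}\sum_{k:\,N_k=N}a_kg_kv_k,\qquad
\rf=A\lambda\sum_NN^{\eps-S}w_N .
\end{equation}

The symbols $v_k$ and $w_N$ are called \emph{letters}. The letter $v_k$ is
\emph{frozen} and has scale $N_k$. The letter $w_N$ is \emph{random} and has scale
$N$. We denote the scale of a letter $\alpha$ by $N(\alpha)$. There are $O(N^d)$
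letters of scale $N$.

A \emph{tree} is either a letter $\alpha$ or an ordered triple
$[\tau_1,\tau_2,\tau_3]$ of trees. The letters occurring in $\tau$, counted with
multiplicity, are its \emph{leaves}, and $|\tau|$ is their number. Define
\[
R_\alpha\coloneqq e^{it\Delta}\alpha,\qquad
R_{[\tau_1,\tau_2,\tau_3]}\coloneqq\cN(R_{\tau_1},R_{\tau_2},R_{\tau_3}).
\]
Each $R_\tau$ is linear or antilinear in each leaf. It has bounded Fourier
support, and so lies in $X\cap Y$ by Lemmas~\ref{lem:multilinear}
and~\ref{lem:bernstein}. The \emph{weight} of $\tau$ is
\[
h(\tau)\coloneqq\sum_{\alpha\text{ leaf of }\tau}\big(B+\eps\log N(\alpha)\big)
\ge B|\tau| .
\]

A tree with $j$ internal vertices has $n=2j+1$ leaves. Its shape is determined by
recording, in depth-first order, which of its $3j+1$ vertices are leaves. There
are therefore at most $2^{3j+1}\le3^n$ shapes. Hence, for any function
$\beta\ge0$ on the letters,
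\begin{equation}\label{eq:count}
\sum_{|\tau|=n}\ \prod_{\alpha\text{ leaf of }\tau}\beta(\alpha)
\le\Big(3\sum_\alpha\beta(\alpha)\Big)^n .
\end{equation}

The main estimate of the paper is the following.

\begin{proposition}\label{prop:trees}
With probability at least $1-4e^{-\lambda^2}$, every tree $\tau$ satisfies
\begin{equation}\label{eq:trees}
\|R_\tau\|_X\le\kappa^{n-1}\frac{e^h}{h^{D+1}},\qquad
\|R_\tau\|_Y\le\kappa^{n}\frac{e^h}{h},
\end{equation}
where $n=|\tau|$ and $h=h(\tau)$.
\end{proposition}

We first show how it implies Theorem~\ref{thm:prob}.

\begin{corollary}\label{cor:series}
On the event of Proposition~\ref{prop:trees}, let
$\phi=\sum_\alpha c_\alpha\alpha$ with
$\|c\|\coloneqq\sum_\alpha|c_\alpha|N(\alpha)^\eps<\infty$. Then the terms
\eqref{eq:zn} belong to $X\cap Y$, and $\|z_n\|_Y\le(3e^B\kappa\|c\|)^n$.
\end{corollary}

\begin{proof}
Put $c_{[\tau_1,\tau_2,\tau_3]}=c_{\tau_1}\overline{c_{\tau_2}}c_{\tau_3}$. By
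\eqref{eq:count}, $\sum_{|\tau|=n}|c_\tau|e^{h(\tau)}\le(3e^B\|c\|)^n$. So, by
\eqref{eq:trees}, the series $\sum_{|\tau|=n}c_\tau R_\tau$ converges absolutely
in $X\cap Y$ and obeys the stated bound. By \eqref{eq:tri} these sums satisfy the
recursion \eqref{eq:zn}, so they are the $z_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prob}]
Apply Corollary~\ref{cor:series} to \eqref{eq:blocks}, for which
$\|c\|=A\lambda\sum_NN^{2\eps-S}\lesssim\lambda\|f\|_{H^S}$.
\end{proof}

We turn to Proposition~\ref{prop:trees}. In a tree $\tau$ of weight $h$, call a
random leaf \emph{high} if its scale exceeds $h^{2/\eps}$. Let $\cF(\tau)$ be the
finite set of trees obtained by replacing each high leaf by any frozen letter of
the same scale. If there are no high leaves, $\cF(\tau)=\{\tau\}$. Every
$\tau'\in\cF(\tau)$ has the same weight and the same number of leaves as $\tau$.

\begin{lemma}\label{lem:narrow}
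If $h=h(\tau)$ and $\tau'\in\cF(\tau)$, then
$\|R_{\tau'}\|_Y\le\kappa h^D\|R_{\tau'}\|_X$.
\end{lemma}

\begin{proof}
The Fourier support of $v_k$ lies in a cube of side $2$, and that of $w_N$ in a
cube of side $4N$. So each leaf of $\tau'$ has Fourier support in a cube of side
$4h^{2/\eps}$. Side lengths add under $\cN$, wherever the cubes are centered.
Thus Lemma~\ref{lem:bernstein} applies with
$\rho=4|\tau|h^{2/\eps}\le h^{2+2/\eps}$, provided $B\ge4$.
\end{proof}

We also need a moment bound, proved in Appendix~\ref{sec:chaos}. The symbol
$g_{k_j}^*$ stands for either $g_{k_j}$ or its conjugate, the choice depending
only on $j$.

\begin{lemma}\label{lem:chaos}
Let $r$ be an even integer and $p$ a multiple of $r$. Let $U_{\mathbf k}$ be
finitely many deterministic functions, indexed by
$\mathbf k=(k_1,\dots,k_m)\in(\Z^d)^m$, with $\|U_{\mathbf k}\|_r\le M$. Then
\[
\E\Big\|\sum_{\mathbf k}U_{\mathbf k}\prod_{j=1}^ma_{k_j}g_{k_j}^*\Big\|_r^p
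\le M^p\big(e\sqrt{mp}\,\big)^{mp}.
\]
\end{lemma}

\begin{lemma}[Freezing the high leaves]\label{lem:freeze}
With probability at least $1-2e^{-\lambda^2}$, every tree $\tau$ satisfies
\begin{equation}\label{eq:freeze}
\|R_\tau\|_Y\le\max_{\tau'\in\cF(\tau)}\|R_{\tau'}\|_Y .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\tau$ of weight $h$ with $m\ge1$ high leaves, and let $M$ be the right-hand
side of \eqref{eq:freeze}. Expanding the high leaves by \eqref{eq:blocks} gives
\[
R_\tau=\theta\sum_{\mathbf k}R_{\tau(\mathbf k)}\prod_{j=1}^ma_{k_j}g_{k_j}^*,
\qquad 0<\theta\le(\lambda h^2)^{-m}.
\]
Here $\theta$ is deterministic, and $\tau(\mathbf k)\in\cF(\tau)$ is the tree
whose $j$-th high leaf is replaced by $v_{k_j}$.

Condition on the $g_k$ with $N_k\le h^{2/\eps}$. This fixes $M$ and all the
$R_{\tau(\mathbf k)}$, and the remaining variables $g_{k_j}$ are independent of
the conditioning. If $B^2\ge4d$, we can choose a multiple $p$ of $4d$ with
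$\lambda^2h^2\le p\le2\lambda^2h^2$. Since $m\le h$, Lemma~\ref{lem:chaos} gives,
for $r\in\{4,2d\}$, the conditional bound
\[
\E\|R_\tau\|_r^p\le M^p\Big(\frac{e\sqrt{mp}}{\lambda h^2}\Big)^{mp}
\le M^p\Big(\frac{e\sqrt2}{\sqrt h}\Big)^{mp}\le M^pe^{-p},
\]
provided $B\ge2e^4$. By Markov's inequality, \eqref{eq:freeze} fails for $\tau$
with probability at most $2e^{-\lambda^2h^2}$.

If $B\ge D+1$, then $\lambda^2h^2\ge\lambda^2+h^2-1\ge\lambda^2+Dh$. By
\eqref{eq:count}, the probability that \eqref{eq:freeze} fails for some tree is
thus at most
\[
2e^{-\lambda^2}\sum_\tau e^{-Dh(\tau)}
\le2e^{-\lambda^2}\sum_{n\ge1}\Big(3e^{-DB}\sum_\alpha N(\alpha)^{-D\eps}\Big)^n .
\]
The sum over letters converges because $D\eps>d$. So the sum over $n$ is at most
$1$ for large $B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trees}]
By independence and Jensen's inequality,
$\E\exp(\sum_ka_k^2|g_k|^2)\le\prod_k2^{a_k^2}=2$. Hence
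$\sum_ka_k^2|g_k|^2\le\lambda^2$ with probability at least $1-2e^{-\lambda^2}$,
and then every letter has $L^2$ norm $O(1)$. We work on the intersection of this
event with that of Lemma~\ref{lem:freeze}, and argue by induction on $n$. Assume
both bounds in \eqref{eq:trees} for all trees with fewer than $n$ leaves.

\textbf{Step 1: the bound in $X$ for all trees with $n$ leaves.} If $n=1$, then
$\|R_\tau\|_X\lesssim1$ by \eqref{eq:strichartz}. This is at most $e^hh^{-D-1}$
when $B$ is large, since $h\ge B$.

Otherwise $\tau=[\tau_1,\tau_2,\tau_3]$, and the weights $h_j=h(\tau_j)\ge B$ add
up to $h$. Choose $i$ with $h_i\ge h/3$. By \eqref{eq:tri} and the induction
hypothesis, with $C=C(d)$,
\[
\|R_\tau\|_X\le C\|R_{\tau_i}\|_X\prod_{j\ne i}\|R_{\tau_j}\|_Y
\le C\kappa^{n-1}\frac{e^{h_i}}{h_i^{D+1}}\prod_{j\ne i}\frac{e^{h_j}}{h_j}
\le\frac{3^{D+1}C}{B^2}\,\kappa^{n-1}\frac{e^h}{h^{D+1}} .
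\]
This is the desired bound if $B^2\ge3^{D+1}C$.

\textbf{Step 2: the bound in $Y$.} Let $|\tau|=n$. The trees in $\cF(\tau)$ have
$n$ leaves and weight $h$, so Step 1 applies to them. By Lemmas~\ref{lem:freeze}
and~\ref{lem:narrow},
\[
\|R_\tau\|_Y\le\max_{\tau'\in\cF(\tau)}\|R_{\tau'}\|_Y
\le\kappa h^D\max_{\tau'\in\cF(\tau)}\|R_{\tau'}\|_X\le\kappa^n\frac{e^h}{h}.
\qedhere
\]
\end{proof}

\section{Conclusion: proof of the main theorems}\label{sec:conclusion}

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:global}]
Taking $T_0=\infty$ and letting $\lambda\to\infty$ in Theorem~\ref{thm:prob} shows
that, almost surely, all the $z_n$ are defined on $[0,\infty)$. Set
\begin{equation}\label{eq:T}
T\coloneqq\sup\Big\{t\ge0:\ \sum_{n\ge1}\|z_n\|_{L^{d+2}([0,t)\times\R^d)}
\le\delta\Big\}.
\end{equation}
By monotone convergence, $T\ge T_0$ exactly when \eqref{eq:small} holds on
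$[0,T_0)$. In particular $T$ is measurable. When $T>0$, Theorem~\ref{thm:det}
applies on $[0,T)$ and gives existence and uniqueness, and also scattering if
$T=\infty$.

It remains to estimate $T$. Given $T_0\in(0,\infty]$, let
$\lambda=\delta/(2C_1\kappa\|f\|_{H^S})$. If $\lambda\ge1$, then on the event of
Theorem~\ref{thm:prob} the sum in \eqref{eq:small} is at most
$\sum_{n\ge1}(\delta/2)^n\le\delta$. Therefore
\[
\PP(T<T_0)\le4e^{-\lambda^2}
=4\exp\Big(-\frac{\delta^2}{4C_1^2\min(1,T_0^{1/d})\|f\|_{H^S}^2}\Big).
\]
If $\lambda<1$, this holds trivially. Letting $T_0\downarrow t$ gives
\eqref{eq:tail}, and hence $T>0$ almost surely. Taking $T_0=\infty$ gives
Theorem~\ref{thm:global}.
\end{proof}

Finally, we relax the assumption on the random variables.

\begin{proposition}\label{prop:heavy}
Suppose only that the $g_k$ are independent and centered, with
$\sup_k\E|g_k|^p<\infty$ for every $p<\infty$. Then the existence, uniqueness, and
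scattering statements of Theorems~\ref{thm:local} and~\ref{thm:global} still hold
with $T>0$ almost surely, and $\PP(T=\infty)\to1$ as $\|f\|_{H^S}\to0$.
\end{proposition}

\begin{proof}
Let $g_k'=g_k\mathbf{1}_{\{|g_k|\le N_k^\eps\}}$, and write
\[
g_k=3N_k^\eps\,\tilde g_k+b_k,\qquad
\tilde g_k\coloneqq\frac{g_k'-\E g_k'}{3N_k^\eps}.
\]
The $\tilde g_k$ are independent, centered, and bounded by $2/3$, so they satisfy
\eqref{eq:g}. Since $\E g_k=0$, we have
$\E|b_k|\le2\E|g_k-g_k'|\lesssim N_k^{-d-1}$. Thus
$b\coloneqq\sum_k|b_k|<\infty$ almost surely. If the letters $w_N$ are built from
the $\tilde g_k$, then
\[
\rf=3A\lambda\sum_NN^{2\eps-S}w_N+A\sum_kN_k^{-S}a_kb_kv_k ,
\]
and these coefficients satisfy $\|c\|\lesssim(\lambda+b)\|f\|_{H^S}$, because
$3\eps<S$. The event in Corollary~\ref{cor:series} does not depend on $c$, so the
corollary applies to them. As before, the $z_n$ are almost surely well defined,
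and the time \eqref{eq:T} satisfies
\[
\PP(T<T_0)\le4e^{-\lambda^2}
+\PP\big(C\kappa(T_0)(\lambda+b)\|f\|_{H^S}>\delta\big).
\]
Let $T_0\to0$, or take $T_0=\infty$ and let $\|f\|_{H^S}\to0$. Then let
$\lambda\to\infty$, and apply Theorem~\ref{thm:det}.
\end{proof}

\appendix

\section{The multilinear chaos estimate}\label{sec:chaos}

The argument is the classical even-moment proof of Khintchine's inequality.

\begin{proof}[Proof of Lemma~\ref{lem:chaos}]
We first check that, for $y\ge0$,
\begin{equation}\label{eq:mgf}
\sum_{j\ne1}\frac{y^j\,\E|g_k|^j}{j!}=\E\big(e^{y|g_k|}-y|g_k|\big)\le e^{y^2}.
\end{equation}
For $y\le1$, the inequality $e^s-s\le e^{s^2}$, Jensen's inequality, and
\eqref{eq:g} give the bound $2^{y^2}$. For $y\ge1$, the inequality
$y|g_k|\le y^2/4+|g_k|^2$ gives the bound $2e^{y^2/4}\le e^{y^2}$.

Let $F$ be the sum in the lemma, and let $\ell=mp$. Expand
$\|F\|_r^p=\big(\int F^{r/2}\overline F^{r/2}\big)^{p/r}$. The result is a sum,
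over $\ell$-tuples $(k_1,\dots,k_\ell)$, of monomials $\prod_ia_{k_i}g_{k_i}^*$.
By H\"older's inequality their coefficients have modulus at most $M^p$.

Suppose that each index $k$ occurs $j_k$ times in a tuple. The expectation of the
monomial is zero if some $j_k=1$, and has modulus at most
$\prod_ka_k^{j_k}\E|g_k|^{j_k}$ otherwise. There are $\ell!/\prod_kj_k!$ tuples
with these multiplicities. Hence, for any $x>0$,
\begin{align*}
\E\|F\|_r^p
&\le M^p\ell!\sum_{\substack{\sum_kj_k=\ell\\ j_k\ne1}}\ \prod_k
\frac{a_k^{j_k}\E|g_k|^{j_k}}{j_k!}\\
&\le\frac{M^p\ell!}{x^\ell}\prod_k\sum_{j\ne1}\frac{(a_kx)^j\,\E|g_k|^j}{j!}
\le\frac{M^p\ell!}{x^\ell}\,e^{x^2},
\end{align*}
by \eqref{eq:mgf} and $\sum_ka_k^2\le1$. Take $x=\sqrt\ell$ and use
$\ell!\le\ell^\ell$.
\end{proof}

\begin{thebibliography}{CFOU24}

\bibitem[BOP15]{BOP15} \'A. B\'enyi, T. Oh, O. Pocovnicu, \emph{On the
probabilistic Cauchy theory of the cubic nonlinear Schr\"odinger equation on
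$\R^d$, $d\ge3$}, Trans. Amer. Math. Soc. Ser. B 2 (2015).

\bibitem[BOP19]{BOP19} \'A. B\'enyi, T. Oh, O. Pocovnicu, \emph{Higher order
expansions for the probabilistic local Cauchy theory of the cubic nonlinear
Schr\"odinger equation on $\R^3$}, Trans. Amer. Math. Soc. Ser. B 6 (2019).

\bibitem[Bou94]{Bou94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger
equation and invariant measures}, Comm. Math. Phys. 166 (1994).

\bibitem[Bou96]{Bou96} J. Bourgain, \emph{Invariant measures for the
2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).

\bibitem[Bri21]{Bri21} B. Bringmann, \emph{Almost sure local well-posedness for a
derivative nonlinear wave equation}, Int. Math. Res. Not. (2021).

\bibitem[BT08]{BT08} N. Burq, N. Tzvetkov, \emph{Random data Cauchy theory for
supercritical wave equations I: local theory}, Invent. Math. 173 (2008).

\bibitem[Caz03]{Caz03} T. Cazenave, \emph{Semilinear Schr\"odinger equations},
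Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem[CCT03]{CCT03} M. Christ, J. Colliander, T. Tao, \emph{Ill-posedness for
nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem[CFOU24]{CFOU24} J.-B. Casteras, J. F\"oldes, I. Oliveira, G. Uraltsev,
\emph{Probabilistic well-posedness of generalized cubic nonlinear Schr\"odinger
equations with strong dispersion using higher order expansions},
arXiv:2411.18184.

\bibitem[CFU22]{CFU22} J.-B. Casteras, J. F\"oldes, G. Uraltsev, \emph{Almost
sure local well-posedness for cubic nonlinear Schr\"odinger equation with higher
order operators}, arXiv:2203.03500.

\bibitem[CFU24]{CFU24} J.-B. Casteras, J. F\"oldes, G. Uraltsev, \emph{Higher
order expansion for the probabilistic local well-posedness theory for a cubic
nonlinear Schr\"odinger equation}, arXiv:2401.08872.

\bibitem[Chr07]{Chr07} M. Christ, \emph{Power series solution of a nonlinear
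Schr\"odinger equation}, in Mathematical aspects of nonlinear dispersive
equations, Ann. of Math. Stud. 163, 2007.

\bibitem[CM26]{CM26} I. Chevyrev, H. Mirsajjadi, \emph{Subcritical non-linear
heat equations via spectral gap}, arXiv:2608.28317.

\bibitem[DLM19]{DLM19} B. Dodson, J. L\"uhrmann, D. Mendelson, \emph{Almost sure
local well-posedness and scattering for the 4D cubic nonlinear Schr\"odinger
equation}, Adv. Math. 347 (2019).

\bibitem[DNY22]{DNY22} Y. Deng, A. Nahmod, H. Yue, \emph{Random tensors,
propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228
(2022).

\bibitem[Gla77]{Gla77} R. Glassey, \emph{On the blowing up of solutions to the
Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977).

\bibitem[GO14]{GO14} L. Grafakos, S. Oh, \emph{The Kato--Ponce inequality},
Comm. Partial Differential Equations 39 (2014).

\bibitem[LOTT24]{LOTT24} P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis,
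\emph{A diagram-free approach to the stochastic estimates in regularity
structures}, Invent. Math. 237 (2024).

\bibitem[Luo26]{Luo26} Y. Luo, \emph{Almost sure local well-posedness for the
nonlinear Schr\"odinger equations on $\mathbb{T}^d$ with non-algebraic
nonlinearity}, arXiv:2608.04643.

\bibitem[Oh17]{Oh17} T. Oh, \emph{A remark on norm inflation with general initial
data for the cubic nonlinear Schr\"odinger equations in negative Sobolev spaces},
Funkcial. Ekvac. 60 (2017).

\bibitem[PW18]{PW18} O. Pocovnicu, Y. Wang, \emph{An $L^p$-theory for almost sure
local well-posedness of the nonlinear Schr\"odinger equations}, C. R. Math. Acad.
Sci. Paris 356 (2018).

\bibitem[Sie42]{Sie42} C. L. Siegel, \emph{Iteration of analytic functions}, Ann.
of Math. 43 (1942).

\bibitem[SSW21]{SSW21} J. Shen, A. Soffer, Y. Wu, \emph{Almost sure
well-posedness and scattering of the 3D cubic nonlinear Schr\"odinger equation},
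arXiv:2110.11648.

\end{thebibliography}

\end{document}
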